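\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wl}{\overline}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{The germs of non-embeddable $1$-convex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

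\begin{abstract}
We show that the germ of a complex manifold along an exceptional set $S$
occurs on a non-embeddable $1$-convex manifold if and only if no integral
combination of the canonical divisor and the exceptional divisors is ample
on $S$. The dimension and the exceptional set are arbitrary. The proof also
gives, over $\C$, a conjecture of Koll\'ar and Srinivas on local class groups.

We construct $1$-convex threefolds with one-dimensional exceptional set
which are K\"ahler but not embeddable.
\end{abstract}

\maketitle
\section*{Introduction}

Whether a $1$-convex manifold $X$ embeds in some $\C^M\times\PP^N$ is in
general not decided by a neighbourhood of its exceptional set $S$. If $S$ is
a curve, then small neighbourhoods are always embeddable. By results of
Col\c toiu and Vo Van Tan, $X$ itself can then only fail to be so if it is a
threefold and $K_X$ has degree zero on some component of $S$. Examples were
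found in \cite{V,C2,BL}, and Stevens \cite{St} proved that every small
resolution of a three-dimensional terminal hypersurface singularity is
realised. In this paper we determine all germs which occur on non-embeddable
manifolds.

There is an evident obstruction. The canonical bundle and the divisors
contained in $S$ extend to every manifold with the given germ. So if some
$mK+E$, with $m\in\Z$ and $E$ supported on $S$, is ample on $S$, then all
these manifolds are embeddable. Our main result, Theorem~\ref{main}, is that
there is no other obstruction. If no $mK+E$ is ample, the germ occurs on a
simply connected non-K\"ahler manifold which is a resolution of an affine
variety. For curves this says that the necessary condition of Col\c toiu and
Vo Van Tan is sufficient; the theorem of Stevens is the case in which $K$ has
degree zero on all components. In dimension at least three we also find all
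possible images of $\Pic(X)$ in the Picard group of the germ
(Corollary~\ref{pic}).

Stevens adds a very general form of high degree to the equation of the
singularity, and computes the class group of the projective closure. For a
singularity which is not a complete intersection one cannot freely perturb
equations, and one is led to the following problem. Given a normal algebraic
singularity with finitely many prime divisors, find an analytically isomorphic
one whose local class group is generated by these divisors and the canonical
class. Koll\'ar and Srinivas conjectured that this is always possible
\cite[Conjecture 6]{K2}. Without divisors this was proved for isolated complete
intersections by Parameswaran and Srinivas \cite{PS}, and for surfaces by
Parameswaran and van Straten \cite{PvS}. Brevik and Nollet
\cite{BN1,BN2} treated hypersurfaces, and complete intersections of dimension
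at least three, also with divisors. We prove the conjecture for all normal
complex varieties (Corollary~\ref{KS}).

From \cite{PvS} we take the idea of projecting to a hypersurface and perturbing
it without changing its singularities, and from \cite{BN2} that of putting the
divisors in the base locus. Our perturbation leaves a neighbourhood of the
whole base locus unchanged. Instead of a Noether--Lefschetz theorem on the
projective closure we use the topological Lefschetz theorem on the complement
of the base locus. It shows that this part of the new hypersurface is
$2$-connected, which controls holomorphic line bundles as well as algebraic ones.

The construction can be iterated. Alessandrini and Bassanelli \cite{AB} proved
that a K\"ahler $1$-convex manifold with one-dimensional exceptional set is
embeddable, provided that $H_2(X,\Z)$ is finitely generated. We show that this
hypothesis cannot be omitted: every such germ which occurs on a non-embeddable
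manifold also occurs on a K\"ahler one (Theorem~\ref{kaehler}). A related gap
between K\"ahler and Hodge forms, on a Stein manifold with
$H_2\cong\mathbb Q$, was found by Shafikov \cite{Sh}.

Section~\ref{s1} contains definitions and preliminaries.
In Section~\ref{s2} we construct affine varieties with small class group, and
in Section~\ref{s3} we deduce the main result. The K\"ahler manifolds are the
subject of Section~\ref{s4}. We end with examples, and show that in the theorem
of Stevens no genericity beyond smoothness is needed.

\section{1-convex manifolds and their germs}\label{s1}

\begin{defn}
A complex manifold $X$ is \textit{$1$-convex} if it admits a proper holomorphic
map $\pi$ onto a Stein space $Y$, its \textit{Remmert reduction}, such that
$\pi_*\cO_X=\cO_Y$ and $\pi$ is an isomorphism over the complement of a finite
set. If $T$ is the smallest such set, then $S=\pi^{-1}(T)$ is the
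\textit{exceptional set}. We call $X$ \textit{embeddable} if it is isomorphic to
a closed submanifold of some $\C^M\times\PP^N$.
\end{defn}

The space $Y$ is normal, and smooth outside $T$.

\begin{defn}
An \textit{exceptional germ} $(X_0,S)$ is the germ of a $1$-convex manifold of
pure dimension $n\geq2$ along its exceptional set $S\neq\emptyset$. We do not
require $S$ or $X_0$ to be connected. The germ \textit{occurs on} a connected
$1$-convex manifold $X$ if it is isomorphic to the germ of $X$ along its whole
exceptional set.
\end{defn}

\begin{prop}[\cite{Sch}]\label{criterion}
A $1$-convex manifold is embeddable if and only if it carries a line bundle
whose restriction to $S$ is ample.
\end{prop}

Such a line bundle has a metric with positive curvature near $S$, because the
sections of a power, together with holomorphic functions, embed a neighbourhood
of $S$.

The space $S$ is Moishezon, since by Hironaka's Chow lemma $\pi$ is locally
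dominated by a blow-up. So it is an algebraic space \cite{A2}, and the
Nakai--Moishezon criterion applies \cite[Theorem 3.11]{K1}: a line bundle $L$ is
ample on $S$ if and only if $c_1(L)^{\dim V}\cdot V>0$ for every irreducible
$V\subset S$ of positive dimension. In particular, ampleness depends only on the
class $c_1(L)\in H^2(S,\Z)$.

For curves the following is known.

\begin{theorem}[Col\c toiu, Vo Van Tan; see \cite{C2} and {\cite[\S1]{St}}]\label{cvvt}
Let $X$ be a non-embeddable $1$-convex manifold with $\dim S=1$. Then
$\dim X=3$, and $K_X\cdot C=0$ for at least one irreducible component $C$ of $S$.
\end{theorem}

We write $\Pic(X_0,S)$ for the group of germs of holomorphic line bundles along
$S$, and $K$ for the canonical bundle. Let $E_\alpha$ be the irreducible
components of $S$ of dimension $n-1$, if any. An \textit{exceptional divisor} is
an integral combination of the $E_\alpha$. We put
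\[
\Lambda=\Z\,c_1(K)+\sum_\alpha\Z\,c_1(\cO(E_\alpha))\subset H^2(S,\Z)\;.
\]

\begin{lemma}\label{extend}
Let the germ $(X_0,S)$ occur on $X$. An element $L\in\Pic(X_0,S)$ extends to $X$
if and only if $c_1(L)$ lies in the image of $H^2(X,\Z)\to H^2(S,\Z)$.
\end{lemma}
\begin{proof}
As $Y$ is Stein, we have $H^q(X,\cO_X)=\bigoplus_{p\in T}(R^q\pi_*\cO_X)_p$ for
$q\geq1$. So restriction to the germ is an isomorphism on $H^1(\cO)$ and
$H^2(\cO)$. Now compare the exponential sequences. A class in $H^2(X,\Z)$ which
restricts to $c_1(L)$ maps to zero in $H^2(\cO)$, so it is the class of a line
bundle on $X$. On the germ this bundle differs from $L$ by the image of an
element of $H^1(\cO)$, which extends to $X$. The converse is clear.
\end{proof}

\begin{lemma}\label{gysin}
Let $M$ be a connected complex manifold and $A\subsetneq M$ a closed analytic
subset with finitely many irreducible components, such that $M\setminus A$ is
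$2$-connected. Then $M$ is simply connected, and $H^2(M)$, with coefficients in
$\Z$ or $\R$, is generated by the classes of the components of $A$ of codimension
one. If $M$ is quasi-projective and $A$ is algebraic, these components also
generate $\Cl(M)$.
\end{lemma}
\begin{proof}
Put $W=M\setminus A$. The map $\pi_1(W)\to\pi_1(M)$ is surjective. Removing an
analytic set of codimension at least two does not change $H^2(M)$, so we may take
$A$ to be a smooth divisor. Then the statement on $H^2$ follows from the Gysin
sequence $H^0(A)\to H^2(M)\to H^2(W)=0$.

In the algebraic case we have to show that $\Cl(W)=0$. A smooth projective
compactification of $W$ is simply connected, so its class group is finitely
generated, and so is the quotient $\Cl(W)$. By the Kummer sequence
$\Cl(W)/m\Cl(W)$ injects into $H^2(W,\Z/m)=0$ for every $m\geq1$.
Hence $\Cl(W)=0$.
\end{proof}

\section{Affine varieties with small class group}\label{s2}

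Varieties are reduced and defined over $\C$. Unless stated otherwise, open sets
and neighbourhoods are taken in the classical topology.

\begin{lemma}\label{projection}
Let $Y$ be a normal affine variety of pure dimension $n\geq2$, possibly
disconnected, with prime divisors $D_1,\dots,D_r$. There is a finite morphism
$\varphi\colon Y\to\C^{n+1}$, which is the normalisation of a hypersurface $Z$,
such that no $\varphi(D_i)$ lies in $\Sing Z$. If $Y$ is irreducible, we can
arrange that $\varphi^{-1}(\Sing Z)$ has exactly one component $D_0$ of dimension
$n-1$, and that $Z$ consists of two smooth transversal branches at the general
point of $\varphi(D_0)$.
\end{lemma}
\begin{proof}
Embed $Y$ in $\C^N$ by the monomials of degree at most three in a set of
generators of its coordinate ring. Then any four or fewer distinct points of $Y$
are affinely independent. Let $\varphi$ be the restriction of a general linear
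map $\C^N\to\C^{n+1}$. It is finite, because its kernel does not meet the closure
of $Y$ at infinity.

To annihilate one given non-zero vector imposes $n+1$ conditions on the linear
map, and to annihilate two independent ones imposes $2n+2$. Therefore the set
\[
P=\{(y,y')\mid y\neq y',\ \varphi(y)=\varphi(y')\}
\]
has dimension at most $n-1$, and each of the following has dimension at most
$n-2$: the set of $(y,y')\in P$ with $y\in\Sing Y\cup\bigcup D_i$; the set of
triples of distinct points with the same image; the set of tangent directions at
smooth points which are annihilated by $\varphi$. In particular $\varphi$ is
birational onto $Z=\varphi(Y)$. If $y$ is a smooth point, alone in its fibre, at
which $\varphi$ is an immersion, then $Z$ is smooth at $\varphi(y)$. This applies
to the general point of $D_i$. It also shows that $\varphi^{-1}(\Sing Z)$ is the
first projection of $P$, up to a set of dimension at most $n-2$.

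Let now $Y$ be irreducible. Consider the morphism
$\sigma(y,y')=[y-y']\in\PP^{N-1}$ on the complement of the diagonal in
$Y\times Y$. By affine independence $\sigma(y,y')$ determines the set $\{y,y'\}$,
so the image of $\sigma$ has dimension $2n>n+1$. The set $P$ is the inverse image
of a general linear subspace of codimension $n+1$. By Bertini's theorems
\cite[\S6]{J} it is irreducible of dimension $n-1$, and its equations are
transversal at its general point $(y,y')$. Transversality means that
$d\varphi(T_yY)+d\varphi(T_{y'}Y)=\C^{n+1}$. By the dimension counts $y$ and $y'$
are smooth points, they form a whole fibre, and $\varphi$ is an immersion at both.
We take for $D_0$ the closure of the first projection of $P$.
\end{proof}

The next lemma is a version, along an entire subvariety, of the homotopy proof of
finite determinacy due to Mather and Tougeron. We write $\Delta_R\subset\C^{n+1}$
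for the open ball of radius $R$ around the origin.

\begin{lemma}\label{perturb}
Let $Z=V(f)\subset\C^{n+1}$ be a reduced hypersurface, and $B\subset Z$ a closed
algebraic subset containing $\Sing Z$, with ideal $I_B$. Put
$J=(f,\partial_0f,\dots,\partial_nf)$ and $I=I_BJ$, and let $g\in I^2$. For every
$\ep\in\C$ there are an open neighbourhood $O_\ep$ of $B$ and an injective
holomorphic map $\psi_\ep\colon O_\ep\to\C^{n+1}$, which is the identity on $B$,
such that $(f+\ep g)\circ\psi_\ep$ is a unit times $f$. Given $R$, for all small
$\ep$ the set $O_\ep$ contains $\wl\Delta_R$ and $\psi_\ep(\Delta_R)$ is convex.
\end{lemma}
\begin{proof}
Put $F=f+sg$ and $\cJ=(F,\partial_0F,\dots,\partial_nF)\subset\C[x,s]$. We claim
that $g\in I_B\cJ$ in the local ring at every point of
\[
\Gamma=(B\times\C)\cup(\C^{n+1}\times\{0\})\;.
\]
At $(q,0)$ with $q\notin B$ both $I_B$ and $\cJ$ are the unit ideal. Let $\fm$ be
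the maximal ideal at a point of $B\times\C$. The polynomials $g$ and
$\partial_ig$ lie in $I_BJ\subset\fm J$. So $\cJ=J$ in this local ring by
Nakayama's lemma, and $g\in I_B\cJ$.

Thus the zero set of the ideal quotient $(I_B\cJ:g)$ is disjoint from $\Gamma$,
and this quotient contains a polynomial $u$ with $u=1$ on $\Gamma$. Write
$ug=aF+\sum\xi_i\partial_iF$ with $\xi_i\in I_B[s]$. The vector field
\[
v=\partial_s-u^{-1}\sum\xi_i\partial_i
\]
is holomorphic on $\{u\neq0\}$, equals $\partial_s$ along $B\times\C$, and
satisfies $v(F)=(a/u)F$. Let $O_\ep$ be the open set of those $x$ for which the
integral curve of $\ep v$ starting at $(x,0)$ exists up to time $1$, and let
$(\psi_\ep(x),\ep)$ be its end point. Then $\psi_\ep$ is holomorphic and
injective, and it is defined on $B$, where it is the identity. Along integral
curves $F$ satisfies a homogeneous linear differential equation, which gives the
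statement on $f$. Finally $v$ is defined near $\wl\Delta_{R+1}\times\{0\}$. So for
$\ep\to0$ the map $\psi_\ep$ is defined on $\Delta_{R+1}$ and converges to the
identity, together with its derivatives. A $C^2$-small deformation of a ball is
convex.
\end{proof}

We use the Lefschetz theorem in the following form \cite{HL},
\cite[Part II]{GM}. If $U\subset\PP^M$ is a smooth connected locally closed
subvariety of dimension $d$, then $\pi_i(U\cap H)\to\pi_i(U)$ is bijective for
$i\leq d-2$, for all hyperplanes $H$ in a non-empty Zariski open set.

\begin{theorem}\label{model}
Let $Y$ be a normal affine variety of pure dimension $n\geq3$, possibly
disconnected, with prime divisors $D_1,\dots,D_r$, and let $Q\subset Y$ be compact.
There exist an irreducible normal affine variety $Y'$, an open neighbourhood
$\Omega$ of $Q\cup\Sing Y\cup\bigcup D_i$ and an open holomorphic embedding
$j\colon\Omega\to Y'$ with the following properties.
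\begin{enumerate}
\item[(a)] $\Sing Y'=j(\Sing Y)$, and each $D_i'=j(D_i)$ is an algebraic prime
divisor on $Y'$.
\item[(b)] There is a Stein open set $\Omega^\circ$ with
$Q\subset\Omega^\circ\Subset\Omega$, such that $j(\Omega^\circ)$ is Runge in $Y'$.
\item[(c)] If $Y$ is irreducible, then $Y'$ has a closed algebraic subset
$A'\supset\Sing Y'$ with $2$-connected complement, whose components of dimension
$n-1$ are $D_1',\dots,D_r'$ and a prime divisor $D_0'\sim-K_{Y'}$. In particular,
$\Cl(Y')$ is generated by $K_{Y'},D_1',\dots,D_r'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\varphi\colon Y\to Z=V(f)$ as in Lemma~\ref{projection}, and put
\[
B=\Sing Z\cup\varphi(D_1)\cup\dots\cup\varphi(D_r)\;,\qquad
U=\C^{n+1}\setminus B\;.
\]
As $B$ has real codimension at least four, $U$ is $2$-connected. The ideal $I$ of
Lemma~\ref{perturb} has zero set $B$. Let $g_1,\dots,g_m$ generate $I^2$. The
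polynomials $f$, $g_k$ and $x_ig_k$ define a locally closed embedding
$U\to\PP^M$, because where $g_k\neq0$ the coordinates $x_i$ are ratios of these
polynomials. Let $g$ be a general linear combination of the $g_k$ and $x_ig_k$.
For all but finitely many $\ep$ the set $U\cap V(f+\ep g)$ is a general hyperplane
section of $U$. It is therefore cut out transversally, and since $\dim U\geq4$ it
is $2$-connected.

Choose $R$ with $\varphi(Q)\subset\Delta_R$, and fix such an $\ep$, small enough for
Lemma~\ref{perturb}. The hypersurface $Z'=V(f+\ep g)$ contains $B$, and
$Z'\setminus B$ is smooth, connected and dense in $Z'$. So $Z'$ is reduced and
irreducible. Let $\nu\colon Y'\to Z'$ be its normalisation. The isomorphism
$\psi_\ep\colon Z\cap O_\ep\to Z'\cap\psi_\ep(O_\ep)$ lifts to the normalisations:
\[
j\colon\Omega=\varphi^{-1}(O_\ep)\xrightarrow{\ \sim\ }\nu^{-1}(\psi_\ep(O_\ep))\;.
\]
As $\psi_\ep$ is injective and fixes $B$, the map $j$ induces an isomorphism of
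complex spaces from $A=\varphi^{-1}(B)$ onto $A'=\nu^{-1}(B)$. It maps irreducible
components of $A$ to irreducible components of $A'$, and the latter are algebraic.
The $D_i$ are components of $A$, and $Y\setminus A$ and
$Y'\setminus A'\cong Z'\setminus B$ are smooth. This proves (a).

For (b) take $\Omega^\circ=\varphi^{-1}(\Delta_R)$. Its image is the inverse image,
under the finite map $\nu$, of the convex domain $\psi_\ep(\Delta_R)$. So it is
holomorphically convex with respect to $\cO(Y')$, that is, Runge.

Let $Y$ be irreducible. Since $\varphi$ is an isomorphism over
$Z\setminus\Sing Z$, the components of $A$ of dimension $n-1$ are
$D_0,D_1,\dots,D_r$. Put $D_0'=j(D_0)$; it is the only divisor lying over
$\Sing Z'$. The residue of $dx_0\wedge\dots\wedge dx_n/(f+\ep g)$ is a rational
$n$-form on $Y'$, with neither zeros nor poles over the smooth part of $Z'$. At the
general point of $\nu(D_0')$ the hypersurface $Z'$ is isomorphic to $Z$, so it has a
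local equation $w_0w_1=0$, and the form has a simple pole along $D_0'$. Hence
$K_{Y'}\sim-D_0'$. The last statement is Lemma~\ref{gysin} for the smooth locus
of $Y'$.
\end{proof}

The singularities of $Y$ need not be isolated. This allows us to obtain the
conjecture of Koll\'ar and Srinivas also for surfaces, although the next corollary
is not needed later.

\begin{cor}\label{KS}
Let $p$ be a point of a normal complex variety $Y$, and let $D_1,\dots,D_r$ be prime
divisors on $Y$. There exist a normal variety $Y'$, a point $p'$ and prime divisors
$D_i'$, with an analytic isomorphism of germs $(Y,p)\cong(Y',p')$ taking each $D_i$
to $D_i'$, such that the class group of the algebraic local ring $\cO_{Y',p'}$ is
generated by $K_{Y'},D_1',\dots,D_r'$.
\end{cor}
\begin{proof}
We may take $Y$ affine and irreducible. For curves there is nothing to prove, and
for $\dim Y\geq3$ we apply Theorem~\ref{model} with $Q=\{p\}$.

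If $Y$ is a surface, we apply it to $Y\times\C$, the divisors $D_i\times\C$ and
$Q=\{(p,0)\}$. Let $V$ be a normal projective compactification of the resulting
threefold. Its class group is generated by $K_V$, the closures $G_i$ of the
divisors $j(D_i\times\C)$, and divisors at infinity. By the Noether--Lefschetz
theorem of Ravindra and Srinivas \cite{RS}, a very general member $Y'$ of a
sufficiently high multiple of an ample linear system on $V$ is a normal surface, for
which $\Cl(V)\to\Cl(Y')$ is an isomorphism. By Bertini's theorem the
$D_i'=G_i\cap Y'$ are prime divisors.

Very general members are dense. So we can choose $Y'$ in such a way that its
equation has a simple zero $t_0$, close to $0$, on the curve $t\mapsto j(p,t)$. Near
$p'=j(p,t_0)$ the surface $Y'$ is then the graph of a holomorphic function on
$(Y,p)$, and $D_i'$ is the graph over $D_i$. The divisors at infinity miss $p'$, and
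by adjunction $K_V$ restricts to $K_{Y'}$ in $\Cl(\cO_{Y',p'})$.
\end{proof}

\section{Non-embeddable 1-convex manifolds}\label{s3}

We fix an exceptional germ $(X_0,S)$, with contraction
$\pi\colon(X_0,S)\to(Y_0,T)$. Suppose that an irreducible affine variety $Y$ has a
finite subset, outside which it is smooth and along which its germ is identified
with $(Y_0,T)$. Glueing a representative of $X_0$ to $Y\setminus T$ gives a
$1$-convex manifold $X$ on which the germ occurs. We call $\pi\colon X\to Y$ an
\textit{affine model}. The strict transform of a divisor $D\subset Y$ is
denoted by $\wt D$.

On an irreducible normal affine variety of dimension at least two every divisor
class contains a prime divisor. Indeed, finitely many sections of the class embed
the smooth locus in a projective space, and Bertini's theorem applies.

\begin{lemma}\label{algebraic}
Let $n\geq3$ and $L_1,\dots,L_r\in\Pic(X_0,S)$. There exist an affine model
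$X\to Y$, prime divisors $D_i\subset Y$ and exceptional divisors $F_i$, such that
$L_i\cong\cO(\wt D_i+F_i)$ near $S$.
\end{lemma}
\begin{proof}
For $p\in T$ the reflexive hull of $\pi_*L_i$ defines a class $\delta_{i,p}$ in the
class group of the analytic local ring $\cO_{Y_0,p}$. Two germs of line bundles
which have the same class at every $p\in T$ differ by an exceptional divisor.

By Artin's theorem \cite[Theorem 3.8]{A1} the isolated singularity $(Y_0,p)$ is
isomorphic to the germ of an algebraic variety $Y_p$. A finitely generated module
over the completed local ring, which is locally free off the closed point, is the
completion of a module over the henselisation \cite[Th\'eor\`eme 3]{El}. Moreover
the analytic class group injects into that of the completion. So after replacing
$Y_p$ by an \'etale neighbourhood of $p$, the classes $\delta_{i,p}$ come from
$\Cl(Y_p)$. We take $Y_p$ affine, irreducible and smooth outside $p$, and represent
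the classes by prime divisors $D_{i,p}$.

Apply Theorem~\ref{model}(a) to the disjoint union of the $Y_p$, with the divisors
$D_{i,p}$ and $Q=T$. We obtain an irreducible variety $Y$ which defines an affine
model, and on which $\sum_pj(D_{i,p})$ has local class $\delta_{i,p}$ at each $p$.
Let $D_i$ be a prime divisor linearly equivalent to this sum.
\end{proof}

\begin{theorem}\label{h2}
Let $n\geq3$ and $L_1,\dots,L_r\in\Pic(X_0,S)$, where $r\geq0$. There is a simply
connected affine model $X$ to which the $L_i$ extend, such that $H^2(X)$, with
coefficients in $\Z$ or $\R$, is generated by the Chern classes of $K_X$, of the
$\cO(E_\alpha)$ and of these extensions.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{model} to the variety $Y$ and the divisors $D_i$ of
Lemma~\ref{algebraic}, with $Q=T$. By (a) the variety $Y'$ defines an affine model
$\pi\colon X\to Y'$, and $\cO(\wt{D_i'}+F_i)$ extends $L_i$. The complement of
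$\pi^{-1}(A')\cup S$ in $X$ is $Y'\setminus A'$ with finitely many points removed,
so it is $2$-connected. By Lemma~\ref{gysin} the manifold $X$ is simply connected
and $H^2(X)$ is generated by the $E_\alpha$ and $\wt{D_0'},\dots,\wt{D_r'}$.
Finally $K_X+\wt{D_0'}$ is linearly equivalent to an exceptional divisor.
\end{proof}

\begin{cor}\label{pic}
Let $n\geq3$. A subgroup $G\subset\Pic(X_0,S)$ is the image of $\Pic(X)$ for some
manifold $X$ on which the germ occurs if and only if it contains $K$, all
$\cO(E_\alpha)$ and the kernel of $c_1$. One can then take for $X$ an affine model.
\end{cor}
\begin{proof}
The condition is necessary by Lemma~\ref{extend}. Conversely, $H^2(S,\Z)$ is
finitely generated, so $c_1(G)$ is generated by the classes of finitely many
$L_i\in G$. For the model of Theorem~\ref{h2} the image of $H^2(X,\Z)$ is $c_1(G)$.
By Lemma~\ref{extend} the image of $\Pic(X)$ is $c_1^{-1}(c_1(G))=G$.
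\end{proof}

We come to the main result.

\begin{theorem}\label{main}
For an exceptional germ $(X_0,S)$ of any dimension $n\geq2$ the following are
equivalent.
\begin{enumerate}
\item The germ occurs on a non-embeddable $1$-convex manifold.
\item It occurs on a simply connected non-K\"ahler $1$-convex manifold whose
Remmert reduction is an affine variety.
\item No line bundle $K^m\otimes\cO(E)$, with $m\in\Z$ and $E$ an exceptional
divisor, is ample on $S$.
\end{enumerate}
\end{theorem}
\begin{proof}
Embeddable manifolds are K\"ahler, so (2) implies (1). The bundles in (3) extend to
every manifold on which the germ occurs, so (1) implies (3) by
Proposition~\ref{criterion}.

Assume (3). Then $n\geq3$, because on a surface the intersection form on $S$ is
negative definite, so that some exceptional divisor is ample on $S$. Let $X$ be the
model of Theorem~\ref{h2} for $r=0$, and suppose that it has a K\"ahler form
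$\omega$. Let $\theta_k$ be Chern forms of the bundles $K_X$ and $\cO(E_\alpha)$.
Then $[\omega]=\sum a_k[\theta_k]$ with $a_k\in\R$. For rational numbers $b_k$ close
to $a_k$ the form $\omega+\sum(b_k-a_k)\theta_k$ is still positive near the compact
set $S$. A positive multiple of it represents the Chern class of a bundle
$K^m\otimes\cO(E)$. By the Nakai--Moishezon criterion this bundle is ample on $S$,
contrary to (3).
\end{proof}

\begin{cor}\label{curves}
An exceptional germ with $\dim S=1$ occurs on a non-embeddable $1$-convex manifold
if and only if $n=3$ and $K\cdot C=0$ for some irreducible component $C$ of $S$.
\end{cor}
\begin{proof}
Necessity is Theorem~\ref{cvvt}. If the condition holds, then there are no
$E_\alpha$ and all powers of $K$ have degree zero on $C$. So (3) is satisfied.
\end{proof}

\section{K\"ahler manifolds which are not embeddable}\label{s4}

Let $X$ be a K\"ahler $1$-convex manifold with $\dim S=1$. Col\c toiu \cite{C1}
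showed that all relatively compact strongly pseudoconvex domains in $X$ are
embeddable, and by \cite{AB} the same holds for $X$ if $H_2(X,\Z)$ is finitely
generated. To see that it fails in general, we enlarge a neighbourhood of $S$
infinitely often, in such a way that ever higher powers of an ample bundle are
needed to extend it.

\begin{theorem}\label{kaehler}
Suppose that the germ $(X_0,S)$ satisfies the conditions of Theorem~\ref{main}, and
that some $L\in\Pic(X_0,S)$ is ample on $S$. Then the germ occurs on a K\"ahler
$1$-convex manifold which is not embeddable.
\end{theorem}
\begin{proof}
By (3) we have $n\geq3$, and $\Lambda$ does not contain the class of a bundle which
is ample on $S$. So $c_1(L)$ has infinite order modulo $\Lambda$, and
\begin{equation}\label{cap}
\bigcap_{k\geq0}\bigl(\Lambda+\Z\,2^kc_1(L)\bigr)=\Lambda\;.
\end{equation}

We construct affine models $\pi_k\colon X_k\to Y_k$, with line bundles
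$L_k=\cO(\wt D_k+F_k)$, where $D_k$ is a prime divisor and $F_k$ is exceptional.
They will be such that $L_k$ restricts to $L^{2^k}$ on the germ, and that the image
of $H^2(X_k,\Z)$ in $H^2(S,\Z)$ is $\Lambda+\Z\,2^kc_1(L)$. For $k=0$ we use
Theorem~\ref{h2}; from here on $X_0$ and $Y_0$ denote this model.

Let $X_k$ be given. The squared norm in an affine embedding of $Y_k$ has only
finitely many critical values on $Y_k\setminus T$. So $X_k$ is exhausted by
relatively compact open sets containing $S$, whose inclusions in $X_k$ are homotopy
equivalences. Choose one of them, $N_k$. For $k>0$ we require it to contain the
closure of the image of the set $M_{k-1}$ from the previous step, defined below.
Let $D\sim2D_k$ be a prime divisor on $Y_k$. Then $L_k^2\cong\cO(\wt D+F_{k+1})$ for
some exceptional divisor $F_{k+1}$. Apply Theorem~\ref{model} to $Y_k$, $D$ and
$Q=\pi_k(\wl N_k)$. We get a variety $Y_{k+1}$ with an affine model $X_{k+1}$, a
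divisor $D_{k+1}=j(D)$, and a Stein open set $\Omega_k^\circ\supset Q$, embedded as a
relatively compact Runge subset of $Y_{k+1}$. The embedding lifts to an embedding of
$M_k=\pi_k^{-1}(\Omega_k^\circ)$ in $X_{k+1}$, under which $L_{k+1}$ pulls back to
$L_k^2$. The statement on $H^2(X_{k+1},\Z)$ follows as in the proof of
Theorem~\ref{h2}.

We now have inclusions $N_k\Subset M_k\Subset N_{k+1}$. Let $X=\bigcup N_k=\bigcup M_k$
and $Y=\bigcup\Omega_k^\circ$. Each $\Omega_k^\circ$ is Runge in $Y_{k+1}$, hence in
$\Omega^\circ_{k+1}$. By a theorem of Stein \cite{Ste} such an increasing union is a
Stein space. So $X$ is a connected $1$-convex manifold with Remmert reduction
$\pi\colon X\to Y$, on which the germ occurs. The map $H^2(X,\Z)\to H^2(S,\Z)$ factors
through $H^2(N_k,\Z)=H^2(X_k,\Z)$ for every $k$. By \eqref{cap} its image is $\Lambda$.
Therefore no line bundle on $X$ is ample on $S$, and $X$ is not embeddable.

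Choose a metric $h_0$ on $L_0$ with positive curvature near $S$. With a partition of
unity choose successively metrics $h_{k+1}$ on $L_{k+1}$, equal to $h_k^2$ on $N_k$.
The forms $2^{-k}c_1(L_k,h_k)$ on the sets $N_k$ glue to a closed real $(1,1)$-form
$\theta$ on $X$, which is positive near $S$. Let $\rho$ be the pull-back to $X$ of a
smooth strictly plurisubharmonic exhaustion function of $Y$. Then
$i\partial\bar\partial\rho$ is semipositive, and positive outside $S$. For a convex
increasing function $\chi$ with sufficiently large derivative we obtain
\[
\theta+i\partial\bar\partial(\chi\circ\rho)\geq
\theta+\chi'(\rho)\,i\partial\bar\partial\rho>0\;.
\]
So $X$ is K\"ahler.
\end{proof}

If $S$ is a curve, a bundle $L$ as in the theorem always exists: take small
hypersurfaces transversal to the components of $S$. Hence we have:

\begin{cor}
Every germ satisfying the condition of Corollary~\ref{curves}, in particular every
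non-trivial small resolution of a three-dimensional terminal hypersurface
singularity, occurs on a K\"ahler non-embeddable $1$-convex threefold.
\end{cor}

\section{Specific examples}

\begin{example}
Let $v_1,v_2,v_3$ be the standard basis of $\Z^3$, and put $v_4=(1,1,-1)$ and
$v_5=(1,-1,2)$. These vectors span a cone over a pentagon. Its subdivision into the
unimodular cones $\langle v_1,v_2,v_3\rangle$, $\langle v_1,v_2,v_4\rangle$ and
$\langle v_1,v_3,v_5\rangle$ defines a small resolution of an isolated toric
singularity. The relations $v_3+v_4=v_1+v_2$ and $v_2+v_5=v_1+2v_3$ show that $S$
consists of two rational curves, with normal bundles of type $(-1,-1)$ and $(-1,-2)$.
The degrees of $K$ are $0$ and $1$. So the germ occurs on a non-embeddable threefold,
although the singularity is not $\mathbb Q$-Gorenstein.
\end{example}

\begin{example}
Let $S=\PP^k$ be the zero section of $\cO(-a_1)\oplus\dots\oplus\cO(-a_c)$, with
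$c\geq2$ and all $a_i>0$. The degree of $K$ on $S$ is $\sum a_i-k-1$. So the germ
occurs on a non-embeddable manifold if and only if $\sum a_i=k+1$. With $k=n-2$ and
$\cO(-1)\oplus\cO(2-n)$ we obtain examples in every dimension $n\geq3$, both K\"ahler
and non-K\"ahler.

In dimension four, each of the germs $(\cO(-1)^{\oplus3},\PP^1)$ and
$(\cO(-1)^{\oplus2},\PP^2)$ occurs only on embeddable manifolds. Their disjoint union
occurs on a non-embeddable one, as $K$ has degrees $1$ and $-1$.
\end{example}

For hypersurfaces no projection is needed. Stevens \cite{St} obtains the conclusion
of the next proposition on $\Cl(\wl Y)$ for very general $g$ of unspecified high degree.

\begin{prop}
Let $f\in\C[x_0,\dots,x_n]$, $n\geq3$, define an isolated singularity at the origin,
with Tjurina number $\tau$. Let $g$ be any form of degree
$d\geq\max(\tau+3,\deg f+1)$, such that $V(g)\subset\PP^n$ is smooth and $Y=V(f+g)$
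is smooth outside the origin. Then $(Y,0)\cong(V(f),0)$, the manifold
$Y\setminus\{0\}$ is $2$-connected, and the projective closure satisfies
$\Cl(\wl Y)\cong\Z$. No non-trivial small resolution of $Y$ is K\"ahler.
\end{prop}
\begin{proof}
Let $\mathcal P$ be the span of the monomials of degrees $\tau+2,\dots,d$. In the
local ring at the origin we have $\fm^\tau\subset J$, so the elements of $\mathcal P$
and their partial derivatives lie in $\fm J$. Let $g_0,h\in\mathcal P$. The argument
with Nakayama's lemma in the proof of Lemma~\ref{perturb} gives, near each point of
$\{0\}\times\C$, a lift of $\partial_s$ which is tangent to $V(f+g_0+sh)$ and to
$\{0\}\times\C$. Taking $g_0=0$ and $h=g$ and integrating, we find
$(Y,0)\cong(V(f),0)$.

The linear system $\C f+\mathcal P$ embeds $\C^{n+1}\setminus\{0\}$. Choose $h$ such
that $g+h$ is general in $\mathcal P$, and put $Y_s=V(f+g+sh)$. By the Lefschetz
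theorem $Y_s\setminus\{0\}$ is $2$-connected for all but finitely many $s$. Outside
the origin $\wl Y$ is smooth and transversal to the hyperplane at infinity. So near
each of these points $\partial_s$ has a lift tangent to the family $\wl Y_s$ and to
that hyperplane. We glue these lifts and the one at the origin by a partition of
unity. The resulting flow shows that $Y\setminus\{0\}$ is homeomorphic to
$Y_s\setminus\{0\}$ for small real $s$, and therefore $2$-connected.

By Lemma~\ref{gysin} we have $\Cl(Y)=0$, so $\Cl(\wl Y)$ is generated by the
irreducible hyperplane section at infinity. The same lemma gives $H^2(X,\R)=0$ for a
small resolution $X$. If the resolution is non-trivial, $X$ contains a compact
subvariety of positive dimension, so it has no K\"ahler form.
\end{proof}

\begin{remark}
By Bertini's theorem the hypotheses hold for $g=\sum a_ix_i^d$ with general
coefficients $a_i$. Given an equation $f$ of a singularity with small resolution, of
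any length, one therefore obtains a non-embeddable manifold by adding four monomials.
\end{remark}

\end{document}
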